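\documentclass[reqno,a4paper,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all,cmtip]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\HP}{\mathbb{H}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\tr}[1]{\lVert #1 \rVert_2}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator*{\colim}{colim}

\title[Equivalence Extension and Deloopings]{Equivalence Extension and \\ Deloopings of Compact Lie Groups}
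\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a delooping of the $3$-sphere in homotopy type theory, and more generally a delooping of each compact Lie group.
In particular, $\HP^\infty$ and, for each numeral $n$, the classifying spaces $B\mathrm{O}(n)$ and $B\mathrm{U}(n)$ are definable from univalence and pushouts, without choice, Whitehead's principle, or any device for handling infinite coherence data.
The argument poses delooping as an extension problem for a fibration and solves it by extending equivalences; for general groups, one step uses a pushforward from Sattler's analysis~\cite{Sat} of the glueing construction.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper has two aims.

The first is to deloop the $3$-sphere in homotopy type theory~\cite{HoTT}, that is, to define a pointed connected type whose loop type is $S^3$.
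Classically, the only spheres with a delooping are $S^0$, $S^1$ and $S^3$~\cite{Ada,Jam}.
In type theory, the first two are delooped by Eilenberg--Mac\,Lane types~\cite{LF,BR17}.
For $S^3$, Buchholtz and Rijke constructed an H-space structure~\cite{BR18}, but to our knowledge the existence of a delooping has remained open; see~\cite{Buc} for a discussion.
The usual constructions start from a strictly associative multiplication or from an infinite tower of coherences, and the theory is not known to express either.
Extensions such as two-level type theory~\cite{ACKS} add the means to do so.
Theorem~\ref{sphere} shows that no extension is needed.
Writing $\Fl$ for the manifold of flags in $\mathbb{R}^3$, a delooping is
\begin{equation} \label{formula}
\HP^\infty = \colim\bigl(P \xrightarrow{\varphi} P \xrightarrow{\varphi} \cdots\bigr),
\qquad
P = \tr{\RP^2} \sqcup_{\tr{\Fl}} \tr{\RP^2},
\end{equation}
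where $\varphi$ is induced by squaring symmetric $3 \times 3$ matrices.

The second aim, reached in Theorem~\ref{main}, is to treat all compact Lie groups.
A finite cell structure on such a group $K$ can be read as an iterated pushout of types, giving a type $\ul{K}$.
We construct a delooping $\B K$ of $\ul{K}$ that induces the given multiplication.
It is a finite colimit of $2$-types.

Our method resembles Sattler's construction of model structures~\cite{Sat}.
There, a property that is hard to verify directly is reduced to the extension of fibrations.
Fibrations are in turn extended by extending equivalences, using a pushforward extracted from the glueing construction of Cohen et al.~\cite{CCHM}.
Here, a similar reduction lets us avoid the coherences of a multiplication altogether: to deloop a type, we extend a fibration with that fibre until the total type is contractible.
Inside the type theory, univalence glues the fibration together one cell at a time (Proposition~\ref{extension}).
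Outside, the pushforward formula from the proof of Sattler's equivalence extension property shows that finitely many cells of a special kind suffice (Proposition~\ref{eep}).
These cells are definable because $BH$ is the $2$-truncation of the finite complex $\SU(n)/H$ whenever $H$ has abelian identity component.

The topological input is classical.
For $S^3$, it is the equivariant self-map of $S^4$ of degree zero that goes back to Floyd and to Conner and Montgomery~\cite{CM}.
For general groups, it is Oliver's theorem on actions on disks~\cite{Oli}.
Assembling a classifying space from those of subgroups is also a well-established technique~\cite{DMW,JMO}.
Our contribution is to show that these ideas give an exact construction within type theory.

Classical mathematics is used only in the metatheory, to supply finite diagrams of finite complexes.
The resulting terms assume no axiom beyond univalence and pushouts.
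The group is an external parameter: we obtain $\B\mathrm{U}(n)$ for each numeral $n$, but not as a family over the type of natural numbers.

\subsection*{Organization of the paper}

Section~\ref{sec:criterion} takes place inside type theory and gives a criterion for a sequential colimit to be a delooping.
The remaining sections are metatheoretic.
Section~\ref{sec:setting} introduces the two $\infty$-categories we use, those of closed types and of $G$-spaces, and Section~\ref{sec:preliminary} collects some facts about finite colimits in them.
Section~\ref{sec:eep} proves an equivalence extension property for diagrams of $G$-spaces.
Section~\ref{sec:extension} extends the fibration, and Section~\ref{sec:result} deduces the main results.
For $S^3$ alone, Sections~\ref{sec:orbits} and~\ref{sec:eep} may be skipped.

\section{A criterion for deloopings}
\label{sec:criterion}

Our type theory is that of~\cite{HoTT}.
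It has dependent sums and products, identity types, finite types, natural numbers, and a cumulative hierarchy of univalent universes closed under pushouts.
Sequential colimits and truncations can be built from these~\cite{Rij17}.
We repeatedly use that a map of types over $B$ is an equivalence as soon as its base change along a surjection onto $B$ is one.

The following descent property is standard~\cite{Rij18}.
Its proof uses univalence exactly where~\cite[Section~7]{Sat} uses the equivalence extension property.

\begin{lemma}[Glueing] \label{glueing}
Consider a map of spans from $E_1 \leftarrow E_0 \to E_2$ to $B_1 \leftarrow B_0 \to B_2$ whose two squares are pullbacks.
Let $E \to B$ be the induced map of pushouts.
Then $E_i \to B_i$ is the base change of $E \to B$ for each $i$.
The same holds for maps of sequences and their colimits.
\end{lemma}

\begin{proof}
Let $F_i$ be the family of fibres of $E_i \to B_i$.
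By assumption, the restrictions of $F_1$ and $F_2$ to $B_0$ are both equivalent to $F_0$.
Univalence turns the composite equivalence into a path, so $F_1$ and $F_2$ extend to a family $F$ over $B$.
By the flattening lemma~\cite[Section~6.12]{HoTT}, the total type of $F$ is $E$.
Sequences are treated in the same way.
\end{proof}

To apply this lemma, we need a source of pullback squares.

\begin{definition}[\cite{CR}]
A map $g \colon A \to B$ is \emph{$2$-\'etale} if the square
\[
\xymatrix{
A \ar[r]^{g} \ar[d] & B \ar[d] \\
\tr{A} \ar[r] & \tr{B}
}
\]
is a pullback.
\end{definition}

\begin{lemma} \label{etale}
\leavevmode
\begin{enumerate}
\item[(i)] A $1$-truncated map with $2$-connected domain is $2$-\'etale.
\item[(ii)] If $h$ is surjective and both $h$ and $gh$ are $2$-\'etale, then so is $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), let $g \colon A \to B$ be the map.
As $\tr{A}$ is contractible, the pullback $B'$ of the cospan in the square is a fibre of $B \to \tr{B}$, and hence $2$-connected.
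The fibres of $B' \to B$ are identity types of $\tr{B}$, so this map is $1$-truncated.
By cancellation, the gap map $A \to B'$ is $1$-truncated too.
As a map between $2$-connected types, it is also $1$-connected.
It is therefore an equivalence.

For~(ii), since $h$ is $2$-\'etale, the gap map for $gh$ is the base change of the gap map for $g$ along the surjection $\tr{h}$.
\end{proof}

\begin{theorem} \label{criterion}
Consider a pullback square
\[
\xymatrix{
E \ar[r]^{f} \ar[d]_{\alpha} & E \ar[d]^{\alpha} \\
P \ar[r]^{\varphi} & P
}
\]
in which $P$ is connected and $f$ is homotopic to a constant map.
Let $B$ be the colimit of $P \xrightarrow{\varphi} P \xrightarrow{\varphi} \cdots$.
Given $e : E$, point $B$ by the image of $\alpha(e)$ from the first stage.
Then $B$ is a delooping of the fibre of $\alpha$ over $\alpha(e)$.
\end{theorem}

\begin{proof}
The type $B$ is connected because $P$ is.
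Let $E_\infty$ be the colimit of $E \xrightarrow{f} E \xrightarrow{f} \cdots$.
This sequence interleaves with the constant sequence on $1$, so $E_\infty$ is contractible.
The fibre of $E_\infty \to B$ over the base point is thus $\Omega B$.
By Lemma~\ref{glueing}, it is also the fibre of $\alpha$ over $\alpha(e)$.
\end{proof}

\section{Suitable setting}
\label{sec:setting}

From now on, limits and colimits are meant in the sense of $\infty$-categories~\cite{Lur}.

\subsection{Closed types}

The contexts and substitutions of the type theory form a fibration category $\mathbb{T}$, whose weak equivalences are the provable equivalences~\cite{AKL}.
Let $\C$ be the $\infty$-category obtained by inverting these.
Using dependent sums, we regard its objects as closed types.
We rely on the following standard facts; see~\cite{Kap} and~\cite[Sections~7.5 and~7.6]{Cis}.
\begin{enumerate}
\item[(C.1)] The $\infty$-category $\C$ has finite limits and is locally cartesian closed.
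Pullbacks and exponentials are given by the usual type-theoretic formulas.
\item[(C.2)] Every diagram in $\C$ indexed by a finite poset is equivalent to the image of a diagram in $\mathbb{T}$.
\item[(C.3)] Morphisms in the homotopy category of $\C$ are closed terms of function type up to provable homotopy.
The invertible ones are the provable equivalences.
\end{enumerate}
In particular, an equivalence in $\C$ yields a closed term witnessing it.
We call an object or a map of $\C$ truncated, connected or surjective if this is provable.
By~(C.2), the results of Section~\ref{sec:criterion} apply to squares and cubes in $\C$.

\begin{lemma} \label{closed-types}
The $\infty$-category $\C$ has finite colimits, given by the empty type and pushout types.
They are stable under base change, and pushouts satisfy Lemma~\ref{glueing}.
The operation $\tr{-}$ defines a left adjoint to the inclusion of the $2$-truncated objects.
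\end{lemma}

\begin{proof}
We have $\Map(A, Z) \simeq \Map(1, Z^A)$, and $\Map(1, -)$ preserves limits.
The universal property of a pushout type says that $Z^{(-)}$ takes its defining square to a pullback.
Hence so does $\Map(-, Z)$.
The same argument applies to the empty type and, for $2$-truncated $Z$, to the equivalence $Z^{\tr{A}} \to Z^A$.
Stability under base change follows from~(C.1).

A square in $\mathbb{T}$ becomes a pullback or a pushout in $\C$ exactly when the relevant comparison map becomes invertible.
By~(C.3), this happens exactly when the square is provably a pullback or a pushout.
So Lemma~\ref{glueing} transfers to $\C$ by~(C.2).
\end{proof}

\subsection{Spaces with a group action}

For a small $\infty$-category $\Orb$, let $\Fin(\Orb)$ be the closure of the representables under finite colimits in presheaves on $\Orb$.
Functors $\Orb \to \C$ and transformations between them extend uniquely to functors $\Fin(\Orb) \to \C$ preserving finite colimits and transformations between those~\cite[Proposition~5.3.6.2]{Lur}.

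Let $G$ be a compact Lie group.
All subgroups are assumed closed.
We write $\Sp_G$ for the $\infty$-category of $G$-CW complexes, whose objects we call \emph{$G$-spaces}.
By Elmendorf's theorem~\cite{Elm}, it is the $\infty$-category of presheaves on the full subcategory $\Orb_G$ of orbits $G/H$.
A $G$-space is \emph{finite} if it lies in $\Fin(\Orb_G)$.

The underlying space $uZ$ of a $G$-space $Z$ is its value at the free orbit $G$, so $u$ preserves limits and colimits.
A map inverted by $u$ is an \emph{underlying equivalence}.
Induction $G \times_H (-)$ identifies $\Sp_H$ with the slice of $\Sp_G$ over $G/H$.
Base change along a map $G/H' \to G/H$ then corresponds to restriction along an embedding $H' \to H$ given by conjugation.

We quote two theorems.

\begin{theorem}[Illman~\cite{Ill}] \label{illman}
A compact smooth $G$-manifold, with or without boundary, admits a finite $G$-CW structure.
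\end{theorem}

\begin{theorem}[Oliver~\cite{Oli}] \label{oliver}
If the identity component of $G$ is not abelian, then $G$ acts smoothly on some closed disk without fixed points.
\end{theorem}

\begin{definition}
A compact Lie group is \emph{virtually abelian} if its identity component is abelian.
Let $\Orb_G^{\mathrm{va}} \subseteq \Orb_G$ be the full subcategory of orbits $G/H$ with $H$ virtually abelian.
A $G$-space is \emph{admissible} if it lies in the closure $\A_G$ of $\Orb_G^{\mathrm{va}}$ under finite colimits.
\end{definition}

Left Kan extension identifies $\A_G$ with $\Fin(\Orb_G^{\mathrm{va}})$.
Since orbits are compact manifolds, the underlying space of a finite $G$-space is finite.

\begin{lemma} \label{admissible}
Compact smooth $G$-manifolds with virtually abelian isotropy groups are admissible.
Admissible spaces are stable under induction, restriction to subgroups, and product with finite $G$-spaces.
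\end{lemma}

\begin{proof}
The first claim follows from Theorem~\ref{illman}.
The three operations preserve finite colimits in each variable, so it suffices to consider orbits.
In each case the result is a compact smooth manifold whose isotropy groups embed in a virtually abelian group.
\end{proof}

\section{Preliminary notions}
\label{sec:preliminary}

\subsection{Cartesian transformations}

A natural transformation is \emph{cartesian at} a map if its naturality square at that map is a pullback.
It is \emph{cartesian} if this holds at every map.

\begin{lemma} \label{cartesian}
Let $\alpha \colon \Psi \to \Phi$ be a transformation between functors $\Fin(\Orb) \to \C$ that preserve finite colimits.
If $\alpha$ is cartesian at all maps of $\Orb$, then it is cartesian.
\end{lemma}

\begin{proof}
Call $Z$ \emph{good} if $\alpha$ is cartesian at every map from a representable to $Z$.
In that case, $\alpha$ is cartesian at every map $Z' \to Z$.
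Indeed, both sides of the gap map
\[
\Psi Z' \to \Phi Z' \times_{\Phi Z} \Psi Z
\]
preserve finite colimits in the object $Z'$ over $Z$, and $Z'$ is built from representables by such colimits.
It remains to show that every object is good.

Representables are good by assumption, and the initial object is vacuously good.
Let $Z$ be the pushout of $Z_1 \leftarrow Z_0 \to Z_2$ with $Z_1$ and $Z_2$ good.
Then $\alpha$ is cartesian at both maps of the span.
By Lemma~\ref{closed-types}, it is cartesian at $Z_1 \to Z$ and $Z_2 \to Z$.
Pushouts of presheaves are computed pointwise, so every map from a representable to $Z$ factors through $Z_1$ or $Z_2$.
Pasting pullbacks shows that $Z$ is good.
\end{proof}

\subsection{Finite spaces as types}

The $\infty$-category of finite spaces is $\Fin(1)$.
Let $L \mapsto \ul{L}$ be the functor from it to $\C$ that preserves finite colimits and sends the point to $1$.
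It takes spheres to the spheres of type theory.

\begin{lemma} \label{realization}
\leavevmode
\begin{enumerate}
\item[(i)] Let $E \to L$ and $L' \to L$ be maps of finite spaces, the first with finite fibres.
Then $E \times_L L'$ is finite, and $\ul{(-)}$ preserves this pullback.
In particular, $\ul{(-)}$ preserves finite products.
\item[(ii)] If $L$ is connected, then so is $\ul{L}$.
\item[(iii)] The type $\ul{\SU(n)}$ is $2$-connected.
\item[(iv)] If $H$ is virtually abelian, then $\ul{H}$ is $1$-truncated.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(i), view $L$ as an $\infty$-groupoid, so that $\Fin(L)$ consists of the finite spaces over $L$.
The functor $L' \mapsto E \times_L L'$ preserves colimits and sends points to finite spaces, so its values on $\Fin(L)$ are finite.
The transformation $\ul{E \times_L L'} \to \ul{L'}$ is cartesian at the maps of $L$, as these are invertible.
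Now apply Lemma~\ref{cartesian}.

For~(ii), choose a cell structure with a single vertex.
Attaching a cell of positive dimension preserves connectedness.

For~(iii), we use induction, the case $n = 1$ being trivial.
For $n \geq 2$, the type $S^{2n-1}$ is $2$-connected.
By~(i), the fibre of $\ul{\SU(n)} \to S^{2n-1}$ over the base point is $\ul{\SU(n-1)}$.
As the base is connected, all fibres are $2$-connected, and hence so is the total type.

For~(iv), the space $H$ is a finite disjoint union of tori.
By~(i), the type $\ul{H}$ is a finite sum of powers of $S^1$, and $S^1$ is a $1$-type~\cite[Section~8.1]{HoTT}.
\end{proof}

\subsection{Diagrams of orbits}
\label{sec:orbits}

\begin{lemma} \label{poset}
Let $Z$ be a finite $G$-CW complex and $\Orb \subseteq \Orb_G$ a full subcategory containing the orbit types of its cells.
Then $Z$ is the colimit of a diagram $J \to \Orb$ indexed by a finite poset.
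\end{lemma}

\begin{proof}
Every finite simplicial set receives a cofinal map from a finite poset~\cite[Variant~4.2.3.16]{Lur}.
So it suffices to find a diagram indexed by a finite simplicial set.
We use induction on the number of cells.

Suppose that $Z$ is the colimit of $x \colon M \to \Orb$, and attach a cell of type $o \in \Orb$ along a map $S^{m-1} \to Z(o)$.
The space $Z(o)$ is the colimit of $\Map(o, x(-))$.
It is therefore the weak homotopy type of the total space $M \times_{\Orb} \Orb_{o/}$ of the corresponding left fibration.
By simplicial approximation, the attaching map is represented by a map into this simplicial set from a subdivision $N$ of $\partial\Delta^m$.
This amounts to a map $N \to M$ together with an extension of $x$ to $M' = M \sqcup_N N^{\triangleleft}$ sending the cone point to $o$.

The colimit over $M'$ is the pushout of the colimits over $M$ and $N^{\triangleleft}$ along that over $N$~\cite[Proposition~4.4.2.2]{Lur}.
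The cone $N^{\triangleleft}$ is categorically equivalent to $N \times \Delta^1$ with $N \times \{0\}$ collapsed, and $N \times \{1\}$ is cofinal in $N \times \Delta^1$.
Hence the colimit over $M'$ is $Z \sqcup_{S^{m-1} \times o} o$, as required.
\end{proof}

\section{The equivalence extension property}
\label{sec:eep}

We want to replace each orbit in a diagram by an admissible space with the same underlying space.
Replacements chosen separately for each orbit need not form a diagram.
We extend them to one by the pushforward of~\cite[Proposition~5.1]{Sat}.

\begin{proposition}[Equivalence extension for diagrams] \label{eep}
Let $J$ be a finite poset and $Y_1 \colon J \to \Sp_G$ a diagram.
Suppose we are given an underlying equivalence $X_0(j) \to Y_1(j)$ for each $j \in J$.
Then there is a map of diagrams $Y_0 \to Y_1$ whose component at each $j$ is an underlying equivalence factoring through $X_0(j)$.

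If $Y_1(j) = G/H_j$ and $X_0(j) = G \times_{H_j} Z_j$ for admissible $H_j$-spaces $Z_j$, then every $Y_0(j)$ is admissible.
\end{proposition}

\begin{proof}
Let $a$ be the inclusion into $J$ of its discrete set of elements.
Restriction $a^*$ has a right adjoint given by $(a_* X)(j) = \prod_{i \geq j} X(i)$.
We push the map $X_0 \to a^* Y_1$ forward and pull back along the unit:
\[
\xymatrix{
Y_0 \ar[r] \ar[d] & a_* X_0 \ar[d] \\
Y_1 \ar[r] & a_* a^* Y_1 \rlap{.}
}
\]
Since $u$ preserves limits, the right map consists of underlying equivalences, and hence so does the left one.
Explicitly, $Y_0(j)$ is the product over $Y_1(j)$ of the base changes of $X_0(i) \to Y_1(i)$ for all $i \geq j$.
The factor $i = j$ gives the required factorization.

In the situation of the last claim, this description becomes
\[
Y_0(j) \simeq G \times_{H_j} \prod_{i \geq j} \operatorname{res}^{H_i}_{H_j} Z_i .
\]
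The product is finite and nonempty, so Lemma~\ref{admissible} applies.
\end{proof}

\begin{remark}
In~\cite{Sat}, the pushforward is taken along a monomorphism, so the extension restricts to the given equivalence.
Here the restriction only maps to it.
This is enough, because an equivariant map can only enlarge isotropy groups.
\end{remark}

\begin{corollary} \label{contractible}
Every compact Lie group $G$ has an admissible $G$-space whose underlying space is contractible.
\end{corollary}

\begin{proof}
We use lexicographic induction on the dimension and the number of components of $G$, so that the claim may be assumed for all proper subgroups.
If $G$ is virtually abelian, we take the point.

Otherwise, let $D$ be a disk as in Theorem~\ref{oliver}.
By Theorem~\ref{illman} and Lemma~\ref{poset}, it is the colimit of a diagram $Y_1 \colon J \to \Orb_G$ with $J$ a finite poset and $Y_1(j) = G/H_j$ for proper subgroups $H_j$.
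Choose admissible $H_j$-spaces $Z_j$ with $uZ_j$ contractible.
The projections $G \times_{H_j} Z_j \to G/H_j$ are underlying equivalences, so Proposition~\ref{eep} gives a diagram $Y_0$ of admissible spaces.
Its colimit is admissible and has underlying space $uD$.
\end{proof}

We claim no novelty for the statement of this corollary.
Oliver~\cite{Oli} obtains much finer control of isotropy groups by other methods.

\section{The extension property}
\label{sec:extension}

In this section, $G = \SU(n)$.
Define $\Psi \colon \A_G \to \C$ by $\Psi Z = \ul{uZ}$.
This functor preserves finite colimits.
By Lemma~\ref{closed-types}, the truncation maps
\[
\Psi(G/H) \to \tr{\Psi(G/H)}
\]
form a natural transformation on $\Orb_G^{\mathrm{va}}$.
Extending by finite colimits, we obtain a functor $\Phi \colon \A_G \to \C$ and a transformation
\[
\alpha \colon \Psi \to \Phi .
\]
Thus $\Phi Z$ is obtained by truncating the orbits of $Z$ first and assembling them afterwards.
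It plays the role of the Borel construction of $Z$.
We now show that the fibrations $\alpha_{G/H}$ extend over it.

\begin{proposition}[Extension property] \label{extension}
The transformation $\alpha$ is cartesian, its components are surjective, and $\Phi(G) \simeq 1$.
\end{proposition}

\begin{proof}
The last claim is Lemma~\ref{realization}(iii).
Truncation maps are surjective.
The two maps into a pushout are jointly surjective, so surjectivity passes to all components of $\alpha$.

By Lemma~\ref{cartesian}, it remains to show that $\Psi(g)$ is $2$-\'etale for every map $g \colon G/H' \to G/H$ in $\Orb_G^{\mathrm{va}}$.

Suppose first that $H'$ is trivial.
Then $ug$ is a fibre bundle with fibre $H$.
By Lemma~\ref{realization}(i), one fibre of $\Psi(g)$ is $\ul{H}$, which is $1$-truncated by Lemma~\ref{realization}(iv).
The codomain is connected by Lemma~\ref{realization}(ii), so $\Psi(g)$ is $1$-truncated.
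Its domain is $2$-connected, and Lemma~\ref{etale}(i) applies.

In general, let $h \colon G \to G/H'$ be the projection.
By the first case, $\Psi(h)$ and $\Psi(gh)$ are $2$-\'etale.
The map $\Psi(h)$ is surjective, since its domain is pointed and its codomain connected.
We conclude by Lemma~\ref{etale}(ii).
\end{proof}

Call a $G$-space \emph{finite free} if it is built from the free orbit by finite colimits.
For such a space $Z$, the homotopy orbit space $(uZ)_{hG}$ is finite.

\begin{corollary} \label{borel}
\leavevmode
\begin{enumerate}
\item[(i)] The functor $\Phi$ inverts underlying equivalences.
\item[(ii)] Consider a pullback square of $G$-spaces, all four admissible, that exhibits a base change of a map $g$.
If $ug$ has finite fibres, then $\Phi$ preserves the square.
\item[(iii)] We have $\Phi Z \simeq \ul{(uZ)_{hG}}$ naturally in finite free $G$-spaces $Z$.
\end{enumerate}
\end{corollary}

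\begin{proof}
For a map $h$ in $\A_G$, the map $\Psi(h)$ is a base change of $\Phi(h)$ along a surjection.
This gives~(i).

In~(ii), the functor $\Psi$ preserves the square by Lemma~\ref{realization}(i).
Let $Z$ be the codomain of $g$.
Since $\alpha$ is cartesian, the gap map for $\Psi$ is the base change of the gap map for $\Phi$ along the surjection $\alpha_Z$.

In~(iii), both functors preserve finite colimits, and both restrict to the terminal functor on the full subcategory spanned by $G$.
\end{proof}

\section{The deloopings}
\label{sec:result}

We describe group objects as simplicial objects.
The loop group of a pointed object is the \v{C}ech nerve of its base point.
A compact Lie group $K$ gives a group object $K^\bullet$ in finite spaces.
By Lemma~\ref{realization}(i), this gives a group object $\ul{K}^\bullet$ in $\C$.

\begin{theorem}[Main theorem] \label{main}
Let $K$ be a compact Lie group.
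In Martin-L\"of type theory with univalent universes and pushouts, there is a closed pointed connected type $\B K$ with a closed term of type
\[
\Omega \B K \simeq \ul{K} .
\]
This equivalence underlies an equivalence of group objects in $\C$.
The type $\B K$ is a finite colimit of $2$-truncated types.
\end{theorem}

\begin{proof}
Embed $K$ in $G = \SU(n)$ for some $n$.
By Corollary~\ref{contractible}, there is an admissible $K$-space $X$ with $uX$ contractible.
The $G$-space $Y = G \times_K X$ is admissible, and $uY \simeq G/K$.
A point of $uX$ determines a map $g \colon G \to Y$ such that $ug$ is equivalent to the projection $G \to G/K$.
We define
\[
\B K = \Phi Y,
\]
with base point $\Phi(g) \colon 1 \to \B K$.
By construction, this is a finite colimit of $2$-truncated types.
It is connected because it receives the surjection $\alpha_Y$ from the connected type $\ul{G/K}$.

Let $Y_\bullet$ be the \v{C}ech nerve of $g$ in $\Sp_G$.
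The functor $Z \mapsto (uZ)_{hG}$ preserves pullbacks and sends $g$ to the base point $1 \to BK$ of the classifying space.
It therefore sends $Y_\bullet$ to $K^\bullet$.
Each $Y_m$ maps to the free orbit, so it is the product of $G$ with a space, and this space must be $K^m$.
In particular, $Y_m$ is finite free.
By Corollary~\ref{borel}(iii), we have $\Phi(Y_\bullet) \simeq \ul{K}^\bullet$.

The pullbacks $Y_m \simeq Y_{m-1} \times_Y Y_0$ are base changes of $g$, and $ug$ has finite fibre $K$.
By Corollary~\ref{borel}(ii), they are preserved by $\Phi$.
So $\Phi(Y_\bullet)$ is the \v{C}ech nerve of $\Phi(g)$, which is the loop group of $\B K$.
The closed term is provided by~(C.3).
\end{proof}

\begin{remark}
Consider a functor from $\C$ to an $\infty$-topos that preserves finite limits, finite colimits and surjections, such as one induced by a model of the type theory.
It sends $\B K$ to a pointed connected object whose loop group is constant at $K$.
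By~\cite[Lemma~7.2.2.11]{Lur}, this is the constant object at $BK$.
So $\B K$ has the intended meaning in such models.
\end{remark}

\begin{corollary}[Associated bundles] \label{bundles}
For each finite $K$-space $Z$, there is a family of types over $\B K$ with fibre $\ul{uZ}$ at the base point.
It is natural in $Z$.
\end{corollary}

\begin{proof}
In the notation of the previous proof, $Y_Z = G \times_K (X \times Z)$ is admissible by Lemma~\ref{admissible}.
The base change of $Y_Z \to Y$ along $g$ is the finite free $G$-space $G \times uZ$.
By parts~(ii) and~(iii) of Corollary~\ref{borel}, the fibre of $\Phi Y_Z \to \B K$ over the base point is $\ul{uZ}$.
\end{proof}

For example, the standard action of $\mathrm{O}(n)$ on $S^{n-1}$ gives the universal sphere bundle over $\B\mathrm{O}(n)$.

Taking $K = \SU(2)$ in Theorem~\ref{main} deloops $S^3$.
For this group, Theorem~\ref{criterion} lets us replace Oliver's disk by an explicit formula.

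\begin{theorem}[The $3$-sphere] \label{sphere}
There is a map $\varphi \colon P \to P$ for which the type $\HP^\infty$ of~\eqref{formula} is a delooping of $S^3$.
\end{theorem}

\begin{proof}
Let $G = \SU(2)$.
Let $\Sigma \cong S^4$ be the unit sphere in the space of traceless symmetric real $3 \times 3$ matrices, with $G$ acting by conjugation through $\mathrm{SO}(3)$.
Orbits are determined by eigenvalues, and the orbit space is an interval.
Its interior points correspond to matrices with distinct eigenvalues, whose isotropy group is the quaternion group and whose orbit is $\Fl$.
Its two endpoints correspond to matrices with a double eigenvalue, whose isotropy group is the normalizer of a circle and whose orbit is $\RP^2$.
So $\Sigma$ is the double mapping cylinder of $\RP^2 \leftarrow \Fl \to \RP^2$, where the two maps select the first and the last eigenline.
It is admissible, and $\Phi\Sigma$ is the type $P$ of~\eqref{formula}, in which we omitted the underlines.

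Define $f \colon \Sigma \to \Sigma$ by
\[
f(A) = \frac{A^2 - \frac{1}{3}\operatorname{tr}(A^2)\, I}{\bigl\lVert A^2 - \frac{1}{3}\operatorname{tr}(A^2)\, I \bigr\rVert} .
\]
The denominator does not vanish.
If it did, all three eigenvalues of $A$ would be $\pm\lambda$ for some $\lambda$, and $\operatorname{tr}(A) = 0$ would force $\lambda = 0$.
The map $f$ is equivariant and satisfies $f(-A) = f(A)$.
The antipodal map of $S^4$ has degree $-1$, so $f$ has degree zero.
Hence $uf$ factors through the point up to homotopy, and $\Psi(f)$ factors through $1$.

Put $\varphi = \Phi(f)$.
By Proposition~\ref{extension}, the square
\[
\xymatrix{
S^4 \ar[r]^{\Psi(f)} \ar[d]_{\alpha_\Sigma} & S^4 \ar[d]^{\alpha_\Sigma} \\
P \ar[r]^{\varphi} & P
}
\]
is a pullback, and $P$ is connected because $\alpha_\Sigma$ is surjective.
Choose a map $G \to \Sigma$.
The naturality square of $\alpha$ at this map is a pullback, and $\Phi(G) \simeq 1$.
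So the fibre of $\alpha_\Sigma$ over the resulting point of $P$ is $\Psi(G) \simeq S^3$.
Now apply Theorem~\ref{criterion}, with $e$ the image of a point of $\Psi(G)$.
\end{proof}

\begin{remark}
The two deloopings of $S^3$ agree if we take $K = G = \SU(2)$ in the proof of Theorem~\ref{main}.
By Corollary~\ref{borel}(i), the projection $\Phi(X \times \Sigma) \to \Phi\Sigma$ is an equivalence, and it commutes with the maps induced by $f$.
Thus $\HP^\infty$ is the colimit of a sequence over $\Phi X = \B\SU(2)$.
By Corollary~\ref{bundles}, the fibre of this sequence over the base point is the sequence of iterates of $\Psi(f)$, whose colimit is contractible.
As $\B\SU(2)$ is connected, the map $\HP^\infty \to \B\SU(2)$ is an equivalence.
\end{remark}

Unlike the group, the dimension in our last statement is an internal variable.

\begin{corollary}[Quaternionic projective spaces]
There is a family of types $\HP^m$ over $m : \mathbb{N}$, with colimit $\HP^\infty$, together with maps $S^{4m+3} \to \HP^m$ whose fibres are merely equivalent to $S^3$.
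\end{corollary}

\begin{proof}
We follow the join construction~\cite{Rij17,BR17}.
Let $\HP^m \to \HP^\infty$ be the $(m+1)$-fold fibrewise join of the base point $1 \to \HP^\infty$.
The colimit of these types is the image of the base point, which is all of $\HP^\infty$.
The fibre of $\HP^m \to \HP^\infty$ over the base point is the $(m+1)$-fold join of $S^3$, which is $S^{4m+3}$.
The inclusion of this fibre is a base change of $1 \to \HP^\infty$, so its fibres are merely equivalent to $S^3$.
\end{proof}

\end{document}
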